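\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\MM{{\mathbf M}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Example}[Theorem]{Example}

\let\epsilon\varepsilon

\begin{document}
\title[Morse inequalities on projective manifolds]{The holomorphic Morse inequalities are not sharp on projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

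\begin{abstract}
Demailly's holomorphic Morse inequalities bound the asymptotic growth of $H^q(X,\cL^n)$ by curvature integrals. He asked whether the infimum of these integrals over all metrics is the exact rate of growth, and proved this on projective manifolds for $q=0$ and on projective surfaces for all $q$. We show that the answer is negative on projective manifolds of every dimension $d\ge 5$, in every degree $2\le q\le d-2$.

The examples come from a stronger form of the Morse inequalities. On a toric manifold, the curvature integrals of an arbitrary smooth metric bound the growth of cohomology in every characteristic.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the asymptotic growth of the higher cohomology of a line bundle $\cL$ on a $d$-dimensional projective variety $X$. The growth of sections is well understood. By work of Okounkov \cite{Ok}, Lazarsfeld and Musta\c t\u a \cite{LM}, and Kaveh and Khovanskii \cite{KK}, its rate is the volume of a convex body. Cutkosky \cite{C} determined how far this theory extends to arbitrary projective schemes, and raised the question of whether the volume of a line bundle is always a limit. W.~Li \cite{Li} has recently shown that it is. Much less is known about the functions
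$$
\hat h^q(X,\cL)=\limsup_{n\rightarrow\infty}\frac{h^q(X,\cL^n)}{n^d/d!}
$$
of K\"uronya \cite{Ku} when $0<q<d$, even on smooth complex varieties.

A formula for these functions was proposed by Demailly. Suppose that $X$ is a complex projective manifold and $u\in c_1(\cL)$ is a smooth closed real $(1,1)$-form. Let $X(u,q)$ be the set where $u$ has signature $(d-q,q)$, and let
$$
M_q(u)=\int_{X(u,q)}(-1)^qu^d .
$$
The weak and strong holomorphic Morse inequalities \cite{D1} are
\begin{equation}\label{weak}
\hat h^q(X,\cL)\le \inf_u M_q(u)
\end{equation}
and
\begin{equation}\label{strong}
\limsup_{n\rightarrow\infty}\frac{d!}{n^d}\sum_{j\le q}(-1)^{q-j}h^j(X,\cL^n)\le \inf_u\sum_{j\le q}(-1)^{q-j}M_j(u).
\end{equation}
Demailly \cite{D2}, \cite{D3} asked whether they are always equalities. This would be an asymptotic converse to the Andreotti--Grauert vanishing theorem. He proved equality for $q=0$ and $q=d$, and for all $q$ when $d=2$ \cite{D3}. A qualitative converse, that $q$-ample line bundles \cite{To} are $q$-positive, was disproved by Ottem \cite{Ot} using integral topology. His argument shows that certain signatures must occur somewhere. It gives no lower bound for the integrals $M_q(u)$.

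We give a negative answer to Demailly's question. In Example \ref{Counter} we construct, for all $d\ge 5$ and $2\le q\le d-2$, a line bundle on a smooth projective toric variety of dimension $d$ such that
$$
\inf_uM_q(u)\ge \hat h^q(X,\cL)+\binom{2d}{d}.
$$
The same gap occurs in (\ref{strong}) for $2\le q\le d-3$. The question remains open in dimensions 3 and 4, and in degrees $1$ and $d-1$.

The main result is Theorem \ref{Main}. A smooth projective toric variety with a line bundle has a model $(X_k,\cL_k)$ over every field $k$. We show that
\begin{equation}\label{modp}
\sum_{j\le q}(-1)^{q-j}\hat h^j(X_k,\cL_k)\le \sum_{j\le q}(-1)^{q-j}M_j(u)
\end{equation}
for every field $k$, every $q$, and every smooth $u\in c_1(\cL)$ on the complex manifold $X$. The examples are line bundles with more cohomology in characteristic 2 than in characteristic 0.

For a torus invariant form $u$, (\ref{modp}) is a matter of real Morse theory. For general $u$ the $\overline\partial$-operator only sees characteristic zero, and we need a substitute for it with coefficients in $k$. We find one in Tamarkin's category of filtered sheaves on $\RR^g$ \cite{Ta}. A complex $g$-form which vanishes on no Lagrangian plane defines a family of t-structures on this category (Section \ref{SecSheaves}). Their truncations are sheaf theoretic versions of the Perron envelopes of \cite{HL}. If the truncations preserve finiteness of mass, then the form gives a nonnegative additive length on the hearts, and this property survives deformation of the form (Sections \ref{SecMass} and \ref{SecLength}). We establish it for the special Lagrangian form by induction on $g$ (Section \ref{SecReg}). We then deform that form to the complex Monge--Amp\`ere operator (Section \ref{SecMorse}).

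The expectation that such t-structures exist is due to Thomas and Yau \cite{TY}, Bridgeland \cite{Br} and Joyce \cite{J}. The forms we use were studied by Haiden \cite{Ha} in connection with a conjecture of Kontsevich. The induction in Section \ref{SecReg} is modeled on the construction of stability conditions on products by Y.~Liu \cite{Liu}, which builds on \cite{AP}. Counting bars on a family of Lagrangians in order to measure volume is an idea of \c Cineli, Ginzburg and G\"urel \cite{CGG}.

Derived categories are taken as stable $\infty$-categories. We write $dd^c=\frac{i}{\pi}\partial\overline\partial$. The field $k$ is arbitrary throughout.

\section{Lagrangian planes and filtered sheaves}\label{SecSheaves}

\subsection{Planes}
Let $(x,\xi)$ be coordinates on $T^*\RR^g$. By a {\it plane} we mean a point of the universal cover of the Lagrangian Grassmannian. Fix a lift of the set of graphs $\xi=Qx$, with $Q$ symmetric, and denote the lifted plane by $Q$. For a subspace $W\subset\RR^g$, the plane $(W,Q)$ is the limit of $Q-s\,{\rm pr}_{W^\perp}$ as $s\rightarrow\infty$. Taking $W=0$ gives the vertical plane $P_0$.

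The Lagrangians containing a fixed isotropic $(g-1)$-space form a circle, and we call a lift of this circle a {\it pencil}. Pencils are oriented so that $Q+svv^T$ moves forward with $s$. One turn forward is the deck transformation $L\mapsto L[1]$. Write $L\ge P$ if $L$ can be reached from $P$ by moving forward along finitely many pencils.

Transverse planes have a Maslov index $\mu(L,P)$. It is locally constant and symplectically invariant, $\mu(Q,Q')$ is the number of negative eigenvalues of $Q-Q'$, and
$$
\mu(L[1],P)=\mu(L,P)-1,\qquad \mu(L,P)+\mu(P,L)=g.
$$
Since a positive matrix is a sum of matrices $vv^T$, $\mu(L,P)\le 0$ implies $L\ge P$.

Planes are oriented, and we evaluate constant $g$-forms on their unit $g$-vectors. Let $\alpha_P$ be the unit $g$-form with kernel $P$ whose sign on $L$ is $(-1)^{\mu(L,P)}$. Since the primitive part of $\Lambda^g$ is an irreducible representation of the symplectic group, every constant $g$-form agrees on planes with a linear combination of the $\alpha_P$.

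A constant complex $g$-form $Z$ is {\it elliptic} if it vanishes on no plane and its argument increases along pencils. We fix a continuous argument $\theta$, the {\it phase}. Then $\theta(L[1])=\theta(L)+\pi$, and
\begin{equation}\label{causal}
\theta(L)>\theta(P)\mbox{ implies }L\ge P[1-g].
\end{equation}
Indeed, after lowering $L$ slightly it is transverse to $P$. Then $\mu(P,L)\ge1$, so that $\mu(L,P[1-g])\le 0$.

\begin{Lemma}\label{Forms}
Suppose that $\epsilon>0$ and $H$ is a Hermitian $g\times g$ matrix. Then
$$
Z_{\epsilon,H}=\bigwedge_{j}\Big(\epsilon\,dx_j+i\,d\xi_j+i\sum_lH_{jl}dx_l\Big)
$$
is elliptic. Its phase at $Q$ is $\sum_j\arctan(\lambda_j/\epsilon)$, where the $\lambda_j$ are the eigenvalues of $Q+H$.
\end{Lemma}

\begin{proof}
If the form vanishes on $L$, then $L\otimes\CC$ contains a nonzero vector with $\xi=(i\epsilon-H)x$. This is impossible, as $\overline x\cdot\xi$ is real on $L\otimes\CC$. On a pencil the form is thus an injective linear map $\RR^2\rightarrow\CC$, so its argument is strictly monotone. On the graph of $Q$ it pulls back to $\det(\epsilon+i(Q+H))\,dx$, which gives the phase and the direction of monotonicity.
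\end{proof}

\subsection{Filtered sheaves}
A {\it filtered sheaf} on $\RR^g$ is a functor $t\mapsto A_t$ from $(\RR,\le)$ to the derived category of sheaves of $k$-vector spaces on $\RR^g$, such that $A_t=\colim_{s<t}A_s$. Filtered sheaves are tensored by convolution in $t$. A continuous function $f$ gives the filtered sheaf
$$
\cE(f)_t=k_{\{f+t>0\}},
$$
with canonical maps $\cE(f)\rightarrow\cE(f')$ for $f\le f'$. Write $A(f)=A\otimes\cE(f)$, so that $A(f)_{t,x}=A_{t+f(x),x}$. For a constant $c\ge0$ let $T^c:A(-c)\rightarrow A$ be the canonical map and $A/T^c$ its cone. Two objects are {\it $c$-interleaved} if there are maps $A\rightarrow B(c)$ and $B\rightarrow A(c)$ whose compositions are $T^{2c}$.

Let $\cT_g$ be the category of filtered sheaves with $\colim_tA_t=0$. This is Tamarkin's category \cite{Ta}, \cite{KZ}. Its objects are annihilated by tensoring with a sheaf which is constant in $t$.

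An affine Lagrangian $\Lambda$ parallel to $(W,Q)$ is given by a translate $W'$ of $W$ and a quadratic polynomial $p$ on $W'$ with Hessian $Q|_W$. For $A\in\cT_g$ define
$$
A_\Lambda=R\Gamma_c(W',A(-p))\in\cT_0,\qquad A_{\Lambda[m]}=A_\Lambda[-m].
$$
The constant term of $p$ only translates $t$. For $\Lambda$ parallel to $P_0$ these are the stalks of $A$.

Every linear symplectic map has a lift $\gamma$ to planes, and an autoequivalence $\gamma$ of $\cT_g$, such that $(\gamma A)_{\gamma\Lambda}\cong A_\Lambda$. We call these {\it symmetries}. It is enough to exhibit them for generators of the symplectic group. They are the linear changes of $x$, the twists by quadratic forms, and Tamarkin's Legendre transform $\hat A_\xi=R\Gamma_c(\RR_x,A(-x\xi))$ in one variable \cite{Ta}. The properties of the last one follow from a direct computation. Modulo sheaves constant in $t$, $R\Gamma_c(\RR_\xi,\cE(x\xi+b\xi^2/2))$ is $\cE(-x^2/2b)$ for $b>0$, is $\cE(-x^2/2b)[-1]$ for $b<0$, and is $\cE(0)[-1]$ supported at $x=0$ for $b=0$.

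\subsection{The t-structures}
Let $\cD_P^{\le 0}$, respectively $\cD_P^{\ge1}$, consist of the $A\in\cT_g$ such that $A_\Lambda$ lies in degrees $\le0$, respectively $\ge1$, for all $\Lambda$ parallel to $P$. This is the standard t-structure transported by a symmetry. Since $R\Gamma_c$ on a line has amplitude $[0,1]$,
\begin{equation}\label{mono}
L\ge P\mbox{ implies }\cD_L^{\le0}\subset\cD_P^{\le0}.
\end{equation}
For a set $S$ of planes, let $\cD_S^{\le0}$ be generated under colimits and extensions by the $\cD_P^{\le0}$ with $P\in S$, and let $\cD_S^{\ge1}=\bigcap_{P\in S}\cD_P^{\ge1}$. This is a t-structure (Proposition 1.4.4.11 \cite{Lu}). Its truncations commute with filtered colimits, since $\cD_S^{\ge1}$ is closed under them.

Suppose that $S=S'\times\{P_0\}$ in $T^*\RR^{g-1}\times T^*\RR$. Then the slice functors $A\mapsto A|_{x_g=c}$ take $\cD_S^{\le0}$ to $\cD_{S'}^{\le0}$ and $\cD_S^{\ge1}$ to $\cD_{S'}^{\ge1}$. Thus this t-structure is computed slice by slice.

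Suppose that $Z$ is elliptic. For $S=\{\theta>\phi\}$ we write $\cP(>\phi)=\cD_S^{\le0}$ and $\cP(\le\phi)=\cD_S^{\ge1}$, with truncation triangle $A_{>\phi}\rightarrow A\rightarrow A_{\le\phi}$. Let $\cP(\phi,\phi']=\cP(>\phi)\cap\cP(\le\phi')$. The heart is $\cA_\phi=\cP(\phi,\phi+\pi]$. By (\ref{causal}), (\ref{mono}) and the definitions,
\begin{equation}\label{degrees}
\cP(>\phi)\subset\cD_P^{\le g-1}\mbox{ if }\theta(P)\le\phi,\qquad
\cP(\le\phi)\subset\cD_P^{\ge1}\mbox{ if }\theta(P)>\phi.
\end{equation}
In particular, $\cP(>\phi)$ lies between two shifts of $\cD_{P_0}^{\le0}$.

We call $A\in\cT_g$ {\it bounded}, of radius $R$, if it is cohomologically bounded, is killed by some $T^c$, and $A_\Lambda=0$ whenever $\Lambda$ misses the closed ball of radius $R$. Then $A$ is the Legendre transform of a sheaf supported in $|\xi|\le R$. Comparing the kernels $\cE(x\cdot\xi)$ for nearby $x$, we see that on a set of diameter $\eta$, $A$ is $R\eta$-interleaved with the constant sheaf on any one of its stalks. In the same way, parallel slices at distance $\eta$ are $R\eta$-interleaved. These interleavings are functorial in $A$. It follows that $A_\Lambda$ depends continuously on $\Lambda$ for the interleaving distance.

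\begin{Lemma}\label{Radius}
If $A$ is bounded of radius $R$, then so is $B=A_{>\phi}$. If $g=1$, then every map $H^j(B_\Lambda)\rightarrow H^j(A_\Lambda)$ is injective.
\end{Lemma}

\begin{proof}
Fix a line in $T^*\RR^g$, which after a symmetry is the $\xi_g$-axis. Let $S$ be the set of planes of phase $>\phi-\pi$ which contain it. Every plane lies on a pencil with a member containing the line, so $\cD_S^{\le-1}\subset\cP(>\phi)\subset\cD_S^{\le0}$. Hence $B\rightarrow A$ is injective on all cohomology objects for $S$, and the same is true on each slice. This proves the second statement, and shows that a slice of $B$ vanishes if that of $A$ does. An affine Lagrangian which misses the ball lies in a hyperplane which misses the ball, and the first statement follows.
\end{proof}

\section{Sheaves of finite mass}\label{SecMass}

The cohomology objects of $\cT_0$ are persistence modules. Suppose that such a module $M$ is killed by some $T^c$. Its length is $\len M=\int\dim M_t\,dt$. If the length is finite, then $M$ is a direct sum of interval modules, its bars \cite{CCS}. The number of bars is
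$$
N(M)=\lim_{\epsilon\rightarrow0}\epsilon^{-1}\len(\ker T^\epsilon)=\sup_{\epsilon>0}\epsilon^{-1}\len(\ker T^\epsilon).
$$
A subquotient of $M$ has at most $N(M)$ bars. An $\eta$-interleaving matches the bars of length $>2\eta$ to bars whose endpoints differ by at most $\eta$ \cite{BL}. In particular, $N$ and $\len$ are lower semicontinuous.

For bounded $A$, let $N_P(A)$ and $\len_P(A)$ be the integrals of $\sum_jN(H^jA_\Lambda)$ and $\sum_j\len H^jA_\Lambda$ over the Euclidean space of all $\Lambda$ parallel to $P$. We call $A$ {\it finite} if it is bounded and $N_P(A)<\infty$ for all $P$. A cone of finite objects is finite. The Euler characteristics
$$
\chi_P(A)=\int\sum_j(-1)^j\len H^jA_\Lambda\;d\Lambda
$$
are additive on triangles of finite objects.

Suppose that $f_0\le f_1$ are smooth functions which agree outside a compact set. We call $[f_0,f_1]=\Cone(\cE(f_0)\rightarrow\cE(f_1))$ a {\it lens}. By Morse theory, the endpoints of its bars on $\Lambda$ come from intersections of $\Lambda$ with the graphs of $df_0$ and $df_1$ over that compact set. So a lens is finite, by the area formula.

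A class in $H^j$ of a stalk of $M\in\cT_g$ extends to a ball, on which it dies for large $t$. It is therefore in the image of a map $[f_0,f_1][-j]\rightarrow M$. In particular, lenses generate $\cD_{P_0}^{\le0}$, and each $\cD_P^{\le0}$ is generated by finite objects.

Suppose that $M\in\cT_0$ has finitely many bars. A number $f$ is a {\it critical value} of $M$ if its {\it Morse complex} $V=\Cone(M_{-f-\eta}\rightarrow M_{-f+\eta})$, for small $\eta$, is nonzero. A bar of $H^j$ contributes one dimension to $H^jV$ at its birth and one to $H^{j-1}V$ at its death.

A {\it Lipschitz family} is a family $B_s$, $0\le s\le c$, of finite objects of a common radius, such that $\sup_sN_P(B_s)<\infty$ for each $P$ and $B_s$, $B_{s'}$ are $O(|s-s'|)$-interleaved. The next theorem says that such a family behaves like a moving Lagrangian submanifold. Its proof is in the appendix.

\begin{Theorem}\label{Structure}
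Suppose that $B_s$ is a Lipschitz family. For almost all $(x,s)$, each critical value $f$ of the stalk $(B_s)_x$ has approximate derivatives $\xi=\partial_xf$ and $v=\partial_sf$, and a symmetric approximate Hessian $Q$ in $x$. Let $\nu_{P_0}$ be the measure obtained by counting the tuples
$$
(x,\xi,f,s,v,\tau),\qquad\tau=Q[-j],
$$
with multiplicity $\dim H^jV$, and integrating over $x$ and $s$. Define $\nu_P$ for any $P$ by transport under a symmetry, acting on the 1-jets $(x,\xi,f)$ in the usual way. Then there is a finite measure $\sigma$, independent of $P$, such that $\nu_P=|\alpha_P(\tau)|\,\sigma$ for all $P$.
\end{Theorem}

A tuple with plane $\tau$ thus contributes in degree $\mu(\tau,P)$ to the Morse complexes on the $\Lambda$ parallel to $P$. We deduce that
\begin{equation}\label{variation}
\chi_P(B_c)-\chi_P(B_0)=\int v\,\alpha_P(\tau)\,d\sigma,\qquad
\len_P(B_c)-\len_P(B_0)\le\int|v|\,d\sigma.
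\end{equation}
In fact, for almost every $\Lambda$ the number of bars of length $>\delta$ is bounded in $s$. The length of the image of $T^\delta$ on $H^j(B_s)_\Lambda$ is then Lipschitz in $s$, and its derivative is the signed sum of the velocities $v$ of the endpoints of these bars. Integrating and letting $\delta\rightarrow0$ gives (\ref{variation}).

A constant family gives a measure $\sigma_A$ on the tuples $(x,\xi,f,\tau)$ for each finite $A$. Its total mass $\MM(A)$ is comparable to $\sup_PN_P(A)$. For a triangle $B\rightarrow A\rightarrow A'$, the triangles of Morse complexes give $\sigma_B\le\sigma_A+\sigma_{A'[-1]}$. Since the two ends of a bar lie in adjacent degrees, $\int\alpha_P(\tau)\,d\sigma_A=0$ for all $P$. Hence
\begin{equation}\label{stokes}
\int Z(\tau)\,d\sigma_A=0
\end{equation}
for every constant form $Z$.

\begin{Lemma}\label{Apriori}
Suppose that $Z$ is elliptic and $0\le\phi'-\phi<\pi$. There is a constant $\gamma$ such that $\MM(B)\le\gamma\,\MM(A)$ for every triangle $B\rightarrow A\rightarrow A'$ of finite objects with $B\in\cP(>\phi)$ and $A'\in\cP(\le\phi')$.
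\end{Lemma}

\begin{proof}
We test with planes $P$ from a countable dense set. If $\theta(\tau)<\phi$, there is such a $P$ slightly above $\tau$ with $\theta(P)<\phi$ and $\mu(\tau,P)=g$. If $\theta(\tau)>\phi'$, there is one slightly below $\tau$ with $\theta(P)>\phi'$ and $\mu(\tau,P)=0$. By (\ref{degrees}), $\sigma_B$ is carried by $\{\theta\ge\phi\}$ and $\sigma_{A'[-1]}$ is carried by $\{\theta\le\phi'\}$. So the phases outside $[\phi,\phi']$ have $\sigma_B$-measure at most $\MM(A)$. On the remaining planes ${\rm Re}(e^{-i(\phi+\phi')/2}Z)$ has a positive lower bound, and the lemma follows from (\ref{stokes}) for $B$.
\end{proof}

\begin{Lemma}\label{Compact}
Suppose that $A$ is finite and $\epsilon>0$.
\begin{enumerate}
\item[1.] A map from $A$ to a filtered colimit factors through one of its terms after composition with $T^\epsilon:A(-\epsilon)\rightarrow A$.
\item[2.] A map from $A$ to an object of $\cP(>\phi)$ factors through a finite object of $\cP(>\phi)$ after composition with $T^\epsilon$.
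\end{enumerate}
\end{Lemma}

\begin{proof}
Cover a neighborhood of the support of $A$ by the closed cubes of a grid of mesh $\eta$. Then $R{\rm Hom}(A,B)$ is computed by a \v Cech complex of length at most $2^g$, whose terms are sums of $R{\rm Hom}(A|_K,B|_K)$ over faces $K$. Each $A|_K$ is $O(\eta)$-interleaved with a constant sheaf having finitely many bars, and $R\Gamma(K,-)$ commutes with filtered colimits. So the cone of $\colim R{\rm Hom}(A,B_i)\rightarrow R{\rm Hom}(A,\colim B_i)$ has cohomology killed by $T^{O(\eta)}$. This proves 1.

The objects with the property in 2, for all $A$ and $\epsilon$, include the finite generators of $\cP(>\phi)$. They are closed under $[1]$, and under direct sums by 1. It remains to treat an extension $M'\rightarrow M\rightarrow M''$. We suppress the maps $T^\epsilon$. Factor $A\rightarrow M''$ through a finite $C''\in\cP(>\phi)$. The fiber $A'$ of $A\rightarrow C''$ is finite, so $A'\rightarrow M'$ factors through a finite $C'\in\cP(>\phi)$. Then $A\rightarrow M$ factors through the pushout of $A$ and $C'$ along $A'$, which is an extension of $C''$ by $C'$.
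\end{proof}

\section{Lengths}\label{SecLength}

An elliptic form $Z$ is {\it regular} if $A_{>\phi}$ is finite for every finite $A$ and every $\phi$. In this section we suppose that $Z$ is regular. The finite objects of $\cA_\phi$ then form an abelian subcategory. Write $Z=\sum c_i\alpha_{P_i}$ on planes, and put $Z(A)=\sum c_i\chi_{P_i}(A)$ for finite $A$.

\begin{Proposition}\label{Positive}
Suppose that $B\in\cP(\phi,\phi']$ is finite, where $\phi'\le\phi+\pi$. There is a finite positive measure $\nu$ on the planes with phase in $[\phi,\phi']$ such that $Z(B)=\int Z\,d\nu$, and $\len_P(B)\le\int d\nu$ for all $P$.
\end{Proposition}

\begin{proof}
Suppose that $T^c$ kills $B$. Let $B_s$ be the image of $T^{c-s}$ in the heart $\cA_{\phi'-\pi}$. These subobjects increase from $0$ to $B$. They form a Lipschitz family by Lemmas \ref{Radius} and \ref{Apriori}, and $v\ge0$. For $s<s'$ the quotient $B_{s'}/B_s$ is a quotient of a translate of $B$, so it lies in $\cP(\phi,\phi']$.

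Consider a critical value of $(B_s)_\Lambda$ with $v>0$ and Morse complex $V$. For suitable $s'>s$ near $s$ it has moved up, and $(B_{s'}/B_s)_\Lambda$ is isomorphic to $V$ at the times $t$ which it has crossed. Testing with planes slightly above and below $\tau$ as in Lemma \ref{Apriori}, we find that $\theta(\tau)\in[\phi,\phi']$ almost everywhere on $\{v>0\}$. By (\ref{variation}), we may take for $\nu$ the image of $v\sigma$.
\end{proof}

Thus $\ell_\phi(B)={\rm Im}(e^{-i\phi}Z(B))$ is nonnegative and additive on the finite objects of $\cA_\phi$. The proof also shows that $\ell_\phi(T^\epsilon B)\rightarrow\ell_\phi(B)$ as $\epsilon\rightarrow 0$.

\begin{Lemma}\label{Exhaust}
Suppose that $M\in\cA_\phi$, and consider all maps $C\rightarrow M$ from finite objects of $\cA_\phi$.
\begin{enumerate}
\item[1.] $M$ is the union of their images.
\item[2.] Suppose that $M$ is bounded, and each of these maps factors through a finite $M'$ with $N_P(M')\le\gamma$. Then $N_P(M)\le\gamma$. The same holds for $\len_P$.
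\end{enumerate}
\end{Lemma}

\begin{proof}
Let $M_0$ be the union, and let $C\rightarrow M/M_0$ be a map from a finite object of $\cA_\phi$. By Lemma \ref{Compact}, $C(-\epsilon)\rightarrow M_0[1]$ factors through $C'[1]$ with $C'\in\cP(>\phi)$ finite. The corresponding extension of $C(-\epsilon)$ by $C'$ is finite and maps to $M$, so $C(-\epsilon)\rightarrow M/M_0$ is zero. As $C=\colim C(-\epsilon)$, our map is zero. Since finite objects generate $\cP(>\phi)$, we have $M=M_0$.

Each class in $H^j(M_\Lambda)$ comes from a finite object, and hence from some $C$ by Lemma \ref{Compact}. The number of bars of the image of $H^j(C_\Lambda)\rightarrow H^j(M_\Lambda)$ is lower semicontinuous in $\Lambda$, and is at most $N(H^jM'_\Lambda)$. These functions form a directed family with supremum $N(H^jM_\Lambda)$. Integration commutes with directed suprema of lower semicontinuous functions, which proves 2 for $N_P$. The proof for $\len_P$ is the same.
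\end{proof}

\begin{Theorem}\label{Deform}
Suppose that $Z$ is regular and $Z_1$ is elliptic, with $\sup|\theta-\theta_1|<\pi/2$. Then $Z_1$ is regular.
\end{Theorem}

\begin{proof}
Let $\delta=\sup|\theta-\theta_1|$. The class $\cP_1(>\phi)$ of $Z_1$ lies between $\cP(>\phi+\delta)$ and $\cP(>\phi-\delta)$. It is therefore enough to show that the $Z_1$-truncation $B$ at $\phi$ of a finite $A\in\cP(\phi-\delta,\phi+\delta]$ is finite. This $B$ is bounded, it is a subobject of $A$ in $\cA_{\phi-\delta}$, and $A/B\in\cP(\le\phi+\delta)$.

Given a map $C\rightarrow B$ from a finite object of $\cA_{\phi-\delta}$, let $B'$ be the kernel of $A\rightarrow(A/{\rm im}\,C)_{\le\phi+\delta}$. Then $B'$ is finite and ${\rm im}\,C\subset B'\subset B$. By Lemma \ref{Apriori}, $\MM(B')$ has a bound independent of $C$. So $B$ is finite by Lemma \ref{Exhaust}.
\end{proof}

The induction in the next section requires lengths of objects which are not finite.

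\begin{Proposition}\label{Extend}
The function $\ell_\phi$ extends to an additive function $\cA_\phi\rightarrow[0,\infty]$ which is continuous on directed unions. Suppose that $\psi_1<\psi_2<\psi_3<\psi_1+\pi$ and $M\in\cA_{\psi_1}\cap\cA_{\psi_3}$. Then
\begin{equation}\label{sine}
\sin(\psi_3-\psi_1)\,\ell_{\psi_2}(M)=\sin(\psi_3-\psi_2)\,\ell_{\psi_1}(M)+\sin(\psi_2-\psi_1)\,\ell_{\psi_3}(M).
\end{equation}
If $M$ is also bounded, then $\len_P(M)\le\gamma\,\ell_{\psi_2}(M)$, with $\gamma$ independent of $M$.
\end{Proposition}

\begin{proof}
For a subobject $K$ of a finite $C$, let $\ell(K)$ be the supremum of $\ell=\ell_\phi$ on the finite subobjects of $K$. By Lemma \ref{Compact}, the supremum may be taken over any directed family of finite subobjects with union $K$, and such families exist by Lemma \ref{Exhaust}. It follows that $\ell(K)=\ell(K\cap\ker w)+\ell(wK)$ for a map $w:C\rightarrow C'$ of finite objects, and that $\ell(K+K')+\ell(K\cap K')=\ell(K)+\ell(K')$.

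Put $\ell(C/K)=\ell(C)-\ell(K)$. Two presentations of an object $M$ give the same value, as we see by projecting the kernel of $C\oplus C'\rightarrow M$ to the two factors. For general $M$ take the supremum over subobjects of the form $C/K$. Then $\ell(K'/K)=\ell(K')-\ell(K)$ for $K\subset K'\subset C$. So $\ell$ is additive and continuous on subquotients of finite objects, and hence on their directed unions.

Formula (\ref{sine}) is clear for finite $M$. In general, let $\phi'=\psi_1+\pi$, so that $M\in\cP(\psi_3,\phi']$. A surjection in $\cA_\psi$ between objects of $\cP(\psi_3,\phi']$ has its cone in $\cP(>\psi+\pi)$. It is therefore also surjective in $\cA_{\psi'}$ for $\psi_1\le\psi'\le\psi$. By Lemma \ref{Exhaust} for $\cA_{\psi_3}$, the images of the finite objects $M'\in\cP(\psi_3,\phi']$ exhaust $M$ in all three hearts.

Given such a map $M'\rightarrow M$, choose a finite subobject $K$ of its kernel in $\cA_{\psi_i}$ with colength less than $\epsilon$, and replace $M'$ by $(M'/K)_{\le\phi'}$. This achieves $\ell_{\psi_i}(M')\le\ell_{\psi_i}(M)+\epsilon$, and does not increase $\ell_{\psi_j}(M')$ for $j<i$. Doing this for $i=1,2,3$ in turn, we factor the given map through a finite object satisfying all three inequalities. So the three lengths of $M$ are simultaneous limits of those of finite objects, which gives (\ref{sine}). The last statement follows from Proposition \ref{Positive} and Lemma \ref{Exhaust}.
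\end{proof}

By continuity on unions, $\ell_\phi$ is lower semicontinuous under sequential colimits and for the interleaving distance.

We restate the proposition in terms of slopes. For $a\in[-\infty,\infty)$, let $H_a^j$ be cohomology with values in $\cA_{\arctan a}$. Put
$$
h_a^j=\sqrt{1+a^2}\;\ell_{\arctan a}\circ H_a^j\ \ (a\in\RR),\qquad h_{-\infty}^j=\ell_{-\pi/2}\circ H^j_{-\infty}.
$$
On finite objects the alternating sums of these are ${\rm Im}\,Z-a\,{\rm Re}\,Z$ and ${\rm Re}\,Z$. Suppose that $M\in\cA_{-\pi/2}$ and $a<a'$ are real. Cut $M$ at the slopes $a$ and $a'$, and apply (\ref{sine}) to the three pieces. We obtain $w,w'\in[0,\infty]$ with
\begin{equation}\label{slopes}
h_a^0(M)=h_{a'}^0(M)+w,\quad h_{a'}^1(M)=h_a^1(M)+w',\quad w+w'=(a'-a)h^0_{-\infty}(M).
\end{equation}
Similarly, for any bounded $M$, cutting its cohomology objects at the slope 1 gives
\begin{equation}\label{dominate}
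\len_P(M)\le\gamma\sum_j\big(h^j_{-\infty}(M)+h_1^j(M)\big).
\end{equation}

\section{Regularity}\label{SecReg}

\begin{Theorem}\label{Regular}
All the forms $Z_{\epsilon,H}$ are regular.
\end{Theorem}

By Theorem \ref{Deform}, applied along a path in the parameters, it is enough to treat $Z=Z_{1,0}=\bigwedge(dx_j+i\,d\xi_j)$. We use induction on $g$. The case $g=1$ is Lemma \ref{Radius}, so suppose that $g\ge2$.

The unitary group is transitive on Lagrangians and only multiplies $Z$ by constants. So it suffices to show that $N_{P_0}(A_{>\phi})<\infty$ for finite $A$ and all $\phi$. In this section $(x,\xi)$ denotes the last pair of coordinates. Write $Z=Z'\wedge(dx+i\,d\xi)$, where $Z'$ is regular. After multiplying $Z'$ by $e^{-i\phi}$ we may assume that $\phi=0$.

\subsection{Two slopes}
For $a,b\in[-\infty,\infty)$, let $S(a,b)$ be the set of planes $P'\times l_b$, where $P'$ has $Z'$-phase $>\arctan a$ and $l_b$ is the line of slope $b$. Let $\cU_{a,b}=\cD^{\le0}_{S(a,b)}$, with cohomology functors $H^j_{a,b}$. These are computed on the slices
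$$
M_{b,\xi}=R\Gamma_c(\RR_x,M(-bx^2/2-\xi x))\in\cT_{g-1},\qquad M_{-\infty,\xi}=M|_{x=\xi}.
$$
By (\ref{mono}), $\cU_{a,b}$ decreases in $a$ and $b$, and contains $\cU_{a,-\infty}[1]$ and $\cU_{-\infty,b}[1]$. Write $\cU=\cU_{-\infty,-\infty}$, with heart $\cA$ and cohomology functors $H^j$. As in Lemma \ref{Radius}, for real $a$ we have
\begin{equation}\label{interlace}
\cU[1]\subset\cP(>0)\subset\cU,\qquad \cU_{a,-a}\subset\cP(>0)\subset\cU_{a,-a}[-1].
\end{equation}

For real $a,b$, the class $\cA\cap\cU_{a,-\infty}\cap\cU_{-\infty,b}$ is closed under sums, quotients and extensions. Let $t_{a,b}M$ be the largest subobject of $M\in\cA$ in this class. Since $\cU_{a,b}\subset\cU_{a,-\infty}\cap\cU_{-\infty,b}$,
\begin{equation}\label{sat}
H^0_{a,b}(M/t_{a,b}M)=0.
\end{equation}

Call $M$ {\it tame} if it is cohomologically bounded and, for each $b$, $M_{b,\xi}=0$ for large $|\xi|$. It suffices to check the vanishing for $b=-\infty$ and one real $b$, say $b=0$. Indeed, if $M_{0,\xi}=0$ for $|\xi|>R$, then Legendre inversion gives $R\Gamma_c(\RR_x,M(f))=0$ whenever $|f'|\ge R+1$ everywhere, and only the values of $f$ on the support of $M$ matter. Tameness is preserved by cones, and by $H^j$ as in Lemma \ref{Radius}. It is preserved by $t_{a,b}$, since the slices of $t_{a,b}M$ at $-\infty$ and at $b$ embed in $H^0_{-\infty}$ of those of $M$.

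For tame $M$ the slices depend continuously on $\xi$, so we may define
$$
h^j_{a,b}(M)=\int h_a^j(M_{b,\xi})\,d\xi,\qquad\chi_{a,b}=\sum_j(-1)^jh^j_{a,b},
$$
the latter when all terms are finite. Put $r=\chi_{-\infty,-\infty}$, $D_1=\chi_{0,-\infty}$, $D_2=\chi_{-\infty,0}$ and $e=\chi_{0,0}$. These behave like the rank, the two degrees and the second Chern character of a sheaf on a product of two curves.

\begin{Lemma}\label{RR}
Suppose that $M$ is tame and $b<b'$ are real. Then on $M$,
$$
h^j_{a,b}\le h^j_{a,b'}+(b'-b)h^j_{a,-\infty},\qquad h^j_{a,b'}\le h^j_{a,b}+(b'-b)h^{j-1}_{a,-\infty}.
$$
If all of these numbers are finite, then $\chi_{a,b}-\chi_{a,b'}=(b'-b)\chi_{a,-\infty}$.
\end{Lemma}

\begin{proof}
For a function $f(x)$ let $h^j(f)=\int h_a^j(R\Gamma_c(\RR_x,M(f+\xi x)))\,d\xi$. Let $y=x-x_0$ and $f_1=f+\kappa\max(0,y)$, with $\kappa>0$. Consider the map
$$
\bigoplus_{m\in\ZZ}M(f+m\kappa y)\rightarrow\bigoplus_{m\in\ZZ}M(f_1+m\kappa y)
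$$
which sends the $m$-th summand to the $m$-th by the canonical map, and to the $(m-1)$-st by its negative. Where $y\ne0$, one of these components is an isomorphism, and the other is $T^{\kappa|y|}$, which is locally nilpotent on cohomology. So the cone is supported at $x_0$, where it is a translate of $M|_{x=x_0}$. Add $\xi y$ to $f$, apply $R\Gamma_c$, and integrate the long exact sequence over $0\le\xi<\kappa$. This gives the three assertions with $f_1,f$ in place of the slopes $b,b'$, and $\kappa\,h_a^j(M|_{x=x_0})$ in place of $(b'-b)h^j_{a,-\infty}$.

Now interpolate $(b'-b)x^2/2$ linearly on the grid $x_0+\eta\ZZ$, with error $O(\eta^2)$. Add the relations over the kinks and average over $x_0$. As $\eta\rightarrow0$ we get the inequalities, by lower semicontinuity.

The lengths of $\epsilon$-interleaved objects differ by at most the lengths of their kernels of $T^{2\epsilon}$. By the inequalities applied to $M/T^{2\epsilon}$, the interpolation thus changes $\chi$ on average by at most a constant times $\sum_j(h^j_{a,b'}+h^j_{a,-\infty})(M/T^{2\epsilon})$, where $\epsilon=O(\eta^2)$. This tends to zero by dominated convergence.
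\end{proof}

Call a tame object {\it integrable} if all its $h^j_{a,b}$ are finite. By (\ref{slopes}) and Lemma \ref{RR}, it suffices to check this at the four pairs $(-\infty,-\infty)$, $(a,-\infty)$, $(-\infty,b)$, $(a,b)$, for one choice of real $a,b$. On integrable objects, for real $a,b$,
\begin{equation}\label{bilinear}
\chi_{a,-\infty}=D_1-ar,\quad\chi_{-\infty,b}=D_2-br,\quad\chi_{a,b}=e-aD_2-bD_1+abr.
\end{equation}

A finite object $A$ killed by $T^c$ is integrable, and
\begin{equation}\label{finiteint}
h^j_{a,b}(A)\le\gamma\,c\,\MM(A),
\end{equation}
with $\gamma$ independent of $A$. To see this, push $\sigma_A$ forward by the coordinate defining the slices. By Theorem \ref{Structure}, for almost all $\xi$ a constant times the density of this measure bounds $N_{P'}(A_{b,\xi})$ for a countable dense set of $P'$, and so for all $P'$ by semicontinuity. Thus almost all slices are finite, and $\int\MM(A_{b,\xi})\,d\xi=O(\MM(A))$. Lemma \ref{Apriori} bounds the masses of their truncations, whose bars have length at most $c$. This gives (\ref{finiteint}).

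\begin{Lemma}\label{Degree}
Suppose that $M\in\cA\cap\cP(>0)$ is tame, and that $r(M)$, $h^0_{0,-\infty}(M)$ and $h^0_{-\infty,0}(M)$ are finite. Then $h^1_{0,-\infty}(M)$ and $h^1_{-\infty,0}(M)$ are finite, and $D_1(M)+D_2(M)\ge0$.
\end{Lemma}

\begin{proof}
For a plane $L$, let $r(L)$, $D_1(L)$ and $D_2(L)$ be the values on $L$ of ${\rm Re}\,Z'\wedge dx$, ${\rm Im}\,Z'\wedge dx$ and ${\rm Re}\,Z'\wedge d\xi$. The planes with $\theta(L)>0$, $\theta(L)\ne\pi$ and $r(L)\ne0$ are dense in $\{\theta>0\}$, so by (\ref{mono}) they define the same t-structure. We claim that for such an $L$ there is a rational $a$ with
\begin{equation}\label{split}
\cD_L^{\le0}\subset\cU_{a,-\infty}\cap\cU_{-\infty,-a}.
\end{equation}

If $L$ does not contain $l_b$, it lies on a pencil between $L_b\times l_b$ and $(L_b\times l_b)[1]$, where $L_b$ is its symplectic reduction. The phase of $L_b$ exceeds $\theta(L)-\arctan b-\pi$. The number $Z'(L_b)$ is a positive multiple of $(Z'\wedge(d\xi-b\,dx))(L)$, or of $(Z'\wedge dx)(L)$ if $b=-\infty$.

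If $L_{-\infty}$ has phase $>\pi/2$, then $\cD_L^{\le0}\subset\cU[1]$ and any $a$ will do. Otherwise $\theta(L)<\pi$ and $r(L)>0$, and $L_{-\infty}$ has phase $\arctan(D_1/r)$. Since $D_1+D_2={\rm Im}\,Z(L)>0$, we can choose $-D_2/r<a<D_1/r$. Then $L_{-a}$ has phase $>-3\pi/2$ and ${\rm Re}\,Z'(L_{-a})>0$, so its phase is $>-\pi/2$. This proves (\ref{split}).

Let $a_i$ run through the rationals, taking each value infinitely often. Define $K_0=0$ and $K_{i+1}/K_i=t_{a_i,-a_i}(M/K_i)$. By (\ref{split}), any map from an object of $\cD_L^{\le0}$ to $M/K_i$ becomes zero in a later quotient. So $\colim M/K_i$ lies in $\cP(\le0)$. It also lies in $\cP(>0)$, and hence $M=\bigcup K_i$.

Suppose inductively that $K_i$ satisfies the conclusion of the lemma. Then the three numbers in the hypothesis are finite on $M/K_i$, and so on $K_{i+1}/K_i$. On this piece $h^1_{a_i,-\infty}=h^1_{-\infty,-a_i}=0$. By (\ref{slopes}) and Lemma \ref{RR} its degrees are finite, with $D_1\ge a_ir$ and $D_2\ge-a_ir$. So $K_{i+1}$ satisfies the conclusion. Thus
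$$
(h^1_{0,-\infty}+h^1_{-\infty,0})(K_i)\le(h^0_{0,-\infty}+h^0_{-\infty,0})(M)
$$
for all $i$, and the lemma follows from lower semicontinuity and Fatou's lemma.
\end{proof}

\subsection{Proof of Theorem \ref{Regular}}
Let $A$ be finite and $B=A_{>0}$. By (\ref{interlace}), $H^j_{a,b}(B)\rightarrow H^j_{a,b}(A)$ is injective for all $j$ at the pairs $(-\infty,-\infty)$ and $(a,-a)$. At the pairs $(a,-\infty)$ and $(-\infty,b)$ it is injective for $j\le0$, and $H^j_{a,b}(B)=0$ for $j\ge2$. Lemma \ref{Degree}, applied to $H^0(B)$, controls the remaining degree $j=1$. So $B$ is integrable.

Let $G=B/T^\epsilon\in\cP(>0)$. It is integrable, and all its $\chi_{a,b}$ vanish. The kernel and cokernel of $T^\epsilon$ on $H^j_{a,b}(B)$ have the same length. So the injections above and (\ref{finiteint}) for $A/T^\epsilon$ give
\begin{equation}\label{small}
h^j_{-\infty,-\infty}(G),\ h^j_{0,0}(G),\ h^j_{1,-1}(G)=O(\epsilon)\mbox{ for all }j,\quad h^j_{1,-\infty}(G)=O(\epsilon)\mbox{ for }j<0.
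\end{equation}
We will show that $h^0_{1,-\infty}(G)=O(\epsilon)$.

Fix $m>0$. Define $K'\subset K\subset H^0(G)$ by
$$
K'=t_{1,-m}H^0(G),\qquad J=K/K'=t_{0,0}(H^0(G)/K').
$$
Let $F'$ and $F$ be the fibers of the maps from $G$ to $H^0(G)/K'$ and $H^0(G)/K$. We have a triangle $F'\rightarrow F\rightarrow J$. At each of the four pairs attached to $(1,-m)$, the cohomology of $F'$ injects into that of $G$, by the definition of $K'$ and (\ref{sat}). So $F'$ is integrable. In the same way $J$ is integrable. We have four estimates, with constants independent of $m$.

\begin{enumerate}
\item[1.] $\chi_{1,-1}(F')\le O(\epsilon)$. Indeed $F'\in\cU_{1,-\infty}$, so $H^j_{1,-1}(F')=0$ for $j\ge2$. For $j\le0$ it injects into $H^j_{1,-1}(G)$.
\item[2.] $e(F)\ge-O(\epsilon)$. Indeed $H^j_{0,0}(F)=0$ for $j\ge3$. By (\ref{sat}) it injects into $H^j_{0,0}(G)$ for $j\le1$.
\item[3.] $e(J)\le D_2(J)$. Indeed $H^2_{0,0}(J)=0$, and $H^0_{1,0}(J)=0$ by (\ref{sat}) for $K'$. So $e(J)\le h^0_{0,0}(J)\le h^0_{-\infty,0}(J)=D_2(J)$ by (\ref{slopes}).
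\item[4.] $D_1(F)+D_2(F)\le0$. This is Lemma \ref{Degree} for $H^0(G)/K$.
\end{enumerate}

We also have $r(F')=O(\epsilon)$ and $D_1(J)\ge0$. By (\ref{bilinear}),
\begin{align*}
O(\epsilon)\ge\chi_{1,-1}(F')&=e(F)-e(J)-D_2(F')+D_1(F')-r(F')\\
&\ge D_1(F')-D_2(F)-O(\epsilon)\ \ge\ 2D_1(F')-O(\epsilon).
\end{align*}
Thus $\chi_{1,-\infty}(F')\le O(\epsilon)$. Since $F'\in\cU_{1,-\infty}$, and its negative degrees are bounded by (\ref{small}), we get $h^0_{1,-\infty}(F')=O(\epsilon)$.

Now let $m\rightarrow\infty$. By (\ref{sat}), the colimit $M$ of the objects $H^0(G)/K'$ has $H^0_{1,b}(M)=0$ for all real $b$. The slice of $M$ at $x_0$ is $\colim_mR\Gamma_c(\RR_x,M(m(x-x_0)^2))$, so $H^0_{1,-\infty}(M)=0$. By lower semicontinuity, $h^0_{1,-\infty}(G)=O(\epsilon)$.

Since $\chi_{1,-\infty}(G)=0$, all the $h^j_{1,-\infty}(G)$ are $O(\epsilon)$. Integrating (\ref{dominate}) over the slices gives $\len_{P_0}(B/T^\epsilon)=O(\epsilon)$. Hence $N_{P_0}(B)<\infty$ by Fatou's lemma. \qed

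\section{Morse inequalities over an arbitrary field}\label{SecMorse}

We now take $\RR^g=\CC^d$, with coordinates $z=x+iy$. For a real $(1,1)$-form $u$, let $G_q(u)$ be $(-1)^qu^d$ at the points where $u$ has at most $q$ negative eigenvalues, and zero elsewhere.

A {\it system of Betti numbers} on a triangulated category is a family of functions $\lambda^j$ with values in $[0,\infty)$ having the following properties. They are additive on direct sums, almost all of them vanish on any given object, $\lambda^j(A[1])=\lambda^{j+1}(A)$, and the sums $\lambda^{\le q}=\sum_{j\le q}(-1)^{q-j}\lambda^j$ are subadditive on triangles. Then $\lambda^q=\lambda^{\le q}+\lambda^{\le q-1}$ is subadditive too.

\begin{Proposition}\label{Local}
The triangulated category generated by the lenses on $\CC^d$ has a system of Betti numbers such that, with $f_s=(1-s)f_0+sf_1$,
$$
\lambda^{\le q}([f_0,f_1])\le\int_0^1\!\!\int_{\CC^d}(f_1-f_0)\,G_q(dd^cf_s)\,ds.
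$$
\end{Proposition}

\begin{proof}
First let $Z$ be any regular form. The lengths $\ell_\phi$ of the cohomology objects in $\cA_\phi$ are a system of Betti numbers $\beta^j$, and
$$
\beta^{\le q}(A)=(-1)^q\,{\rm Im}\big(e^{-i\phi}Z(A_{>\phi-q\pi})\big).
$$
Let $\zeta(Q)$ be the density of the pullback of $Z$ to $\RR^g$ by the graph of $Q$. Let $G(Q)$ be $(-1)^q\,{\rm Im}(e^{-i\phi}\zeta(Q))$ if $\theta(Q)>\phi-q\pi$, and zero otherwise. This function is locally Lipschitz.

Suppose that the support of $f_1-f_0$ lies in a ball on which both Hessians are within $\delta$ of $Q$, and let $A=[f_0,f_1]$. On a Lagrangian parallel to $Q-2\delta$, $A$ gives the compactly supported cohomology of the difference of two nested compact convex sets, which is in degree $0$. For $Q+2\delta$ we get the difference of two nested open convex sets, and cohomology in degree $g$. So $A\in\cD^{\le0}_{Q-2\delta}\cap\cD^{\ge g}_{Q+2\delta}$. By (\ref{degrees}), the phases of $A$ lie within $O(\delta)$ of $\theta(Q)$.

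Let $w=\int(f_1-f_0)$. By (\ref{variation}) for the family $[f_0,f_s]$, we have $Z(A)=(\zeta(Q)+O(\delta))w$. It follows that $\beta^{\le q}(A)=(G(Q)+O(\delta))w$. This is immediate unless $\phi-q\pi$ lies in the range of phases of $A$. In that case $Z$ of both truncations lies in a sector of angle $O(\delta)$ by Proposition \ref{Positive}, and both sides are $O(\delta w)$.

Using a partition of unity and small steps in $s$, we write an arbitrary lens as an iterated extension of such lenses. Subadditivity gives, in the limit,
\begin{equation}\label{ellmorse}
\beta^{\le q}([f_0,f_1])\le\int_0^1\!\!\int(f_1-f_0)\,G(D^2f_s)\,ds.
\end{equation}

Let $\Pi$ be the orthogonal projection of $\RR^{2d}\otimes\CC$ onto the vectors of type $(0,1)$. Take $Z=Z_{\epsilon,\Pi/\epsilon}$, which is regular by Theorem \ref{Regular}, and $\phi=d\pi-\pi/2$. As $\epsilon\rightarrow0$, $d$ eigenvalues of $D^2f+\Pi/\epsilon$ are asymptotic to $1/\epsilon$. The others converge to those of the compression of $D^2f$ to $\ker\Pi$, which are the eigenvalues of $(2f_{z_j\overline z_l})$. Thus
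$$
d!\,\pi^{-d}\epsilon^d\,{\rm Im}\big(e^{-i\phi}\zeta(D^2f)\big)\,dx\,dy\rightarrow(dd^cf)^d .
$$
Further, $\theta(D^2f)\rightarrow(d-j)\pi$ where $dd^cf$ has signature $(d-j,j)$. Let $\lambda^j$ be the limit of $d!\,\pi^{-d}\epsilon^d\beta^j$ along an ultrafilter converging to $\epsilon=0$. By (\ref{ellmorse}) and dominated convergence, it is finite and satisfies the stated inequality.
\end{proof}

Call a smooth function $\varphi$ on $\CC^d$ {\it admissible} if it is $2\pi\ZZ^d$-periodic in $y$, and $\pm dd^c\varphi\le dd^c\psi$ for a smooth convex Lipschitz function $\psi(x)$. Let $U=\CC^d/2\pi i\ZZ^d$.

\begin{Proposition}\label{Global}
The triangulated category generated by the $\cE(\varphi)$ with $\varphi$ admissible has a system of Betti numbers $\rho^j$ such that
$$
\rho^{\le q}(\cE(\varphi))\le\int_UG_q(dd^c\varphi).
$$
The $\rho^j$ vanish on every object which is killed by some $T^c$.
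\end{Proposition}

\begin{proof}
Choose a smooth function $0\le\vartheta\le1$ on $\RR^d$, supported in the unit ball and equal to 1 on the ball of radius $1/2$. Put
$$
\vartheta_R=\vartheta(x/R)\vartheta(y/R),\qquad w_R=\sqrt R\,(2\pi)^{-d}\int\vartheta(y/R)\,dy.
$$
The exact functor $\Phi_R(F)=F\otimes[0,\sqrt R\,\vartheta_R]$ takes $\cE(\varphi)$ to the lens $[\varphi,\varphi+\sqrt R\,\vartheta_R]$. Let $\rho^j(F)$ be the limit of $\lambda^j(\Phi_RF)/w_R$ along an ultrafilter as $R\rightarrow\infty$.

We have $\pm dd^c(\sqrt R\,\vartheta_R)\le\kappa\,dd^c|x|^2$ with $\kappa=O(R^{-3/2})$. For $0\le s\le1$, differentiating the determinant gives
$$
|G_q(dd^c(\varphi+s\sqrt R\,\vartheta_R))-G_q(dd^c\varphi)|\le(dd^c(\psi+\kappa|x|^2))^d-(dd^c\psi)^d.
$$
The integral of the right side over $\{|x|\le R\}\subset U$ is a polynomial in $\kappa$ with nonnegative coefficients and no constant term. At $\kappa=1/R$ it is bounded independently of $R$, since the gradient of $\psi+|x|^2/R$ is bounded on $|x|\le R$. So it is $O(\kappa R)$, which tends to zero. The inequality, and with it the finiteness of $\rho^j$, now follow from Proposition \ref{Local}.

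The object $\Phi_R(\cE(\varphi)/T^c)$ equals $\Phi_R([\varphi-c\vartheta_{2R},\varphi])$. This is the cone of a map between two lenses of thickness $c\vartheta_{2R}$, whose Betti numbers are $O(R^d)=o(w_R)$ by the same estimate. So $\rho^j(F/T^c)=0$ for all $F$. If $T^c$ kills $F$, then $F$ is a direct summand of $F/T^c$.
\end{proof}

\begin{Theorem}\label{Main}
Suppose that $X$ is a smooth complex projective toric variety of dimension $d$ and $\cL$ is a line bundle on $X$. Let $k$ be any field, and let $(X_k,\cL_k)$ be defined over $k$ by the same fan and invariant divisor. Then for every smooth closed real $(1,1)$-form $u\in c_1(\cL)$ and every $q$,
$$
\sum_{j\le q}(-1)^{q-j}\hat h^j(X_k,\cL_k)\le\sum_{j\le q}(-1)^{q-j}M_j(u).
$$
In particular, $\hat h^q(X_k,\cL_k)\le M_q(u)$.
\end{Theorem}

\begin{proof}
We first express the cohomology through polytopes, in the manner of \cite{AlP}. Let $\psi_\Gamma(x)=\max_{m\in\Gamma}m\cdot x$ be the support function of a polytope $\Gamma$. Write $\cL$ as a difference of ample line bundles, with lattice polytopes $\Gamma$ and $\Gamma'$. For a nonempty set $I$ of vertices of $\Gamma'$, let $\Gamma_I=\Gamma+{\rm conv}(-I)$. Then
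$$
\psi_\Gamma-\psi_{\Gamma'}=\min_v\psi_{\Gamma_{\{v\}}},\qquad\psi_{\Gamma_I}=\max_{v\in I}\psi_{\Gamma_{\{v\}}}.
$$
Let $K$ be the formal \v Cech complex with terms $K^j=\bigoplus_{|I|=j+1}[\Gamma_I]$. For $m\in\RR^d$, let $K_m$ be the complex of $k$-vector spaces spanned by the $I$ with $m\in\Gamma_I$.

The sets $I$ which meet a given set of vertices span an acyclic complex, unless that set contains all the vertices, when the cohomology is $k$ in degree 0. So replacing $[\Gamma_I]$ by $\cE(\psi_{\Gamma_I})$ gives a resolution of $\cE(\psi_\Gamma-\psi_{\Gamma'})$.

For the same reason, the nef line bundles of the $n\Gamma_I$ resolve the pullback of $\cL_k^n$ to a toric modification on whose cones the $\psi_{\Gamma_{\{v\}}}$ are totally ordered. These bundles have no higher cohomology, and pullback does not change cohomology (Theorems 9.2.3 and 9.2.5 \cite{CLS}, whose proofs work over any field). Hence $h^j(X_k,\cL_k^n)=\sum_{m\in\ZZ^d}h^j(K_{m/n})$, and
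\begin{equation}\label{toric}
\hat h^j(X_k,\cL_k)=d!\int h^j(K_m)\,dm,
\end{equation}
where the limsup is a limit.

Let $\tilde\psi_\Sigma$ be the convolution of $\psi_\Sigma$ with a fixed mollifier. It is convex, admissible, monotone in the polytope $\Sigma$, and at bounded distance from $\psi_\Sigma$. Its Monge--Amp\`ere mass on $U$ is $d!\vol(\Sigma)$. By Proposition \ref{Global}, applied for all $q$, $\rho^j(\cE(\tilde\psi_\Sigma))$ is $d!\vol(\Sigma)$ for $j=0$ and vanishes for $j\ne0$. For a formal complex $C$ of polytopes, let $\cE(C)$ be obtained by replacing $[\Sigma]$ by $\cE(\tilde\psi_\Sigma)$, and the empty polytope by zero.

An exact complex of sheaves $\cE(f)$, with differentials made from the canonical maps, becomes a complex killed by some $T^c$ when the functions are changed by bounded amounts. This is because $T^c$ factors through the exact complex. We use this remark twice.

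First, on the open orbit $U$ we have $u=dd^c\varphi$, where $\varphi$ is the weight of a smooth metric on $\cL$. It is admissible, since $\pm u$ is bounded by an invariant K\"ahler form, and it is at bounded distance from $\psi_\Gamma-\psi_{\Gamma'}$. After subtracting a constant from $\varphi$, we get a map $\cE(\varphi)\rightarrow\cE(K)$ whose cone is killed by some $T^c$. So $\rho^j(\cE(\varphi))=\rho^j(\cE(K))$.

Second, suppose that $H$ is a hyperplane bounding closed half spaces $H^\pm$. If $H$ meets $\Sigma$, then $\psi_\Sigma$ and $\psi_{\Sigma\cap H}$ are the maximum and minimum of the two functions $\psi_{\Sigma\cap H^\pm}$. Intersecting termwise, we obtain a sequence
$$
\cE(C\cap H)\rightarrow\cE(C\cap H^+)\oplus\cE(C\cap H^-)\rightarrow\cE(C)
$$
whose total complex is killed by some $T^c$. The Betti numbers of the first term vanish, as its polytopes have volume zero. So $\rho^j(\cE(C))$ is additive under cutting by hyperplanes.

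Cut $K$ by all the facet hyperplanes of the $\Gamma_I$. In a resulting closed chamber $\Sigma$, each $\Gamma_I\cap\Sigma$ either equals $\Sigma$ or has volume zero. The terms of the first kind form the subcomplex $K_m\otimes[\Sigma]$, for $m$ interior to $\Sigma$. Summing over the chambers and using (\ref{toric}), we get
$$
\rho^j(\cE(\varphi))=d!\int h^j(K_m)\,dm=\hat h^j(X_k,\cL_k).
$$
The theorem now follows from Proposition \ref{Global}.
\end{proof}

\section{Line bundles for which the Morse inequalities are strict}

\begin{Example}\label{Counter}
Suppose that $d\ge5$ and $2\le q\le d-3$. There is a line bundle $\cL$ on a smooth complex projective toric variety $X$ of dimension $d$ such that every smooth $u\in c_1(\cL)$ satisfies
$$
M_j(u)\ge\hat h^j(X,\cL)+\binom{2d}{d}\quad\mbox{for }j=q\mbox{ and }j=q+1,
$$
and
$$
\sum_{j\le q}(-1)^{q-j}M_j(u)\ge\sum_{j\le q}(-1)^{q-j}\hat h^j(X,\cL)+\binom{2d}{d}.
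$$
\end{Example}

\begin{proof}
Let $X$ be the permutohedral variety, whose fan is the barycentric subdivision of the fan of $\PP^d$. It has a ray $e_S=\sum_{i\in S}e_i$ and a divisor $D_S$ for each nonempty proper subset $S$ of $\{0,\ldots,d\}$. Its cones correspond to chains of subsets.

The real projective plane has a triangulation with 6 vertices. The union of the cone over a simplicial complex with the full simplex on its vertices has one more vertex, and has the homotopy type of the suspension. So there is a complex $\Delta$ on $q+4\le d+1$ of our vertices with $\tilde H^q(\Delta,\ZZ)=\ZZ/2$. Let
$$
\cL=\mathcal O_X\Big(\sum_Sa_SD_S\Big),\qquad a_S=\left\{\begin{array}{rl}-1&\mbox{ if }S\in\Delta\\ 1&\mbox{ if }S\not\in\Delta.\end{array}\right.
$$

Over any field $k$, the weight $m$ part of $H^j(X_k,\cL_k^n)$ is $\tilde H^{j-1}(V_{n,m},k)$, where $V_{n,m}$ is the full subcomplex of the fan on the rays with $m\cdot e_S<-na_S$ (Theorem 9.1.3 \cite{CLS}). Let $t_j(n)$ be the total number of cyclic summands of even order in the groups $\tilde H^j(V_{n,m},\ZZ)$, as $m$ varies. By the universal coefficient theorem,
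$$
h^j(X_{\FF_2},\cL_{\FF_2}^n)-h^j(X,\cL^n)=t_{j-1}(n)+t_j(n).
$$
This difference is at least $t_q(n)$ for $j=q$ and $j=q+1$, and its alternating sum over $j\le q$ is $t_q(n)$.

If $|m\cdot e_S|<n$ for all $S$, then $V_{n,m}$ is the barycentric subdivision of $\Delta$. These inequalities define the interior of $n$ times the convex hull of the roots of type $A_d$, which has volume $\binom{2d}{d}/d!$. Thus $\liminf d!\,t_q(n)/n^d\ge\binom{2d}{d}$. The conclusions follow from Theorem \ref{Main} with $k=\FF_2$.
\end{proof}

\section{Appendix}

Here we prove Theorem \ref{Structure}.

For $M\in\cT_0$ and an interval $J=[a,b]$, let $M[J]=\Cone(M_{-b}\rightarrow M_{-a})$. Suppose that $M$ and $M'$ each have exactly one critical value, $f$ and $f'$, in $J$, and that these are interior. We use two elementary facts.
\begin{enumerate}
\item[(i)] If a map $M\rightarrow M'$ is nonzero on the cohomology of $M[J]$, then $f\le f'$. Otherwise the induced map would factor through $M'[[c,b]]=0$ with $f'<c<f$.
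\item[(ii)] If $M$ and $M'$ are $\eta$-interleaved and have no critical values within $3\eta$ of $a$ or $b$, then the interleaving identifies $M[J]$ with $M'[J]$. By (i), $|f-f'|\le\eta$.
\end{enumerate}

A {\it sheet} is a Borel set $E$ of parameters $(x,s)$, with numbers $f_0$ and $\delta$, having the following properties. The diameter of $E$ is much smaller than $\delta$. At each point of $E$ the stalk has finitely many bars and exactly one critical value $f(x,s)$ within $3\delta$ of $f_0$, and $|f-f_0|<\delta$. Countably many sheets account for all critical values of almost all stalks. By (ii), $f$ is Lipschitz on $E$ and its Morse complex $V$ is constant. So $f$ has approximate first derivatives almost everywhere.

\subsection{One variable}
Suppose that $A\in\cT_1$ is bounded of radius $R$, that $(E,f,V)$ is a sheet of $A$, and that the number of bars of $\hat A_\xi$ is integrable in $\xi$. Write $f_\xi(x)=f(x)-\xi x$.

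For $\xi$ outside a null set, which we discard, each critical value $\hat f$ of $\hat A_\xi$ lies on a sheet which has density one at $\xi$, and has a derivative $-x^*$ there. We call $x^*$ its {\it location}. Counting the points $(x^*,\hat f+\xi x^*)$ and integrating in $\xi$ gives a finite measure $\hat\nu$ on $\RR^2$.

\begin{Lemma}\label{Minimum}
Suppose that $a<x<b$ lie in $E$, that $I=[a,b]$ is short, and that $|\xi|\le R$. Suppose that $f_\xi(x)$ is less than $f_\xi(a)$ and $f_\xi(b)$. Then $\hat A_\xi$ has a critical value in $[f_\xi(x)-\gamma|I|,f_\xi(x)]$ which is located in $I$, where $\gamma$ depends only on $R$. If $f_\xi(x)$ is the only such value, then the restriction $\hat A_\xi\rightarrow A_x(-\xi x)$ is surjective on the cohomology of the Morse complexes at $f_\xi(x)$.

If instead $f_\xi(x)$ is greater than $f_\xi(a)$ and $f_\xi(b)$, the same holds for the interval $[f_\xi(x),f_\xi(x)+\gamma|I|]$, with the conclusion that the connecting map $A_x(-\xi x)\rightarrow\hat A_\xi[1]$ is injective.
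\end{Lemma}

\begin{proof}
Let $M_\xi=R\Gamma(I,A(-\xi x))$. The cone of $M_\xi\rightarrow A_x(-\xi x)$ is killed by $T^{O(|I|)}$, since $A(-\xi x)|_I$ is $O(|I|)$-interleaved with a constant sheaf. So $M_\xi[J]\rightarrow V$ is surjective on cohomology for $J=[f_\xi(x)-\gamma|I|,f_\xi(x)+\gamma|I|]$ with $\gamma$ large. This map factors through the one for $J=[f_\xi(x)-\gamma|I|,f_\xi(x)+\eta]$, with $\eta>0$ small, which is thus also surjective.

The stalks of $A(-\xi x)$ at $a$ and $b$ have no critical values in the second interval $J$. By Mayer--Vietoris, $M_\xi[J']$ is a direct summand of $\hat A_\xi[J']$, compatibly for all $J'\subset J$. The same is true for nearby $\xi'$. So the critical values of $M_\xi$ in $J$ are critical values of $\hat A_\xi$, and there is at least one. For $\xi'=\xi+\delta$ with $\delta>0$ we have interleaving maps $M_\xi(-\delta b)\rightarrow M_{\xi'}\rightarrow M_\xi(-\delta a)$. By (i) and (ii), these critical values are located in $I$. This proves the first part.

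For the second part use $M_\xi=R\Gamma_c((a,b),A(-\xi x))[1]$. The connecting map of $(x,b)\subset[x,b)$ gives a map $A_x(-\xi x)\rightarrow M_\xi$, which is an isomorphism for constant sheaves. The same argument shows that $V\rightarrow M_\xi[J]$ is injective on cohomology for $J=[f_\xi(x)-\eta,f_\xi(x)+\gamma|I|]$, and that $M_\xi[J]$ is a summand of $\hat A_\xi[J][1]$.
\end{proof}

Suppose that $E$ has density one at $a$ and $f$ is differentiable there. If $\xi$ lies strictly between $f'(a)$ and $(f(b)-f(a))/(b-a)$, then the lemma applies to points $x\in E$ close to $a$. So these two slopes differ by at most $\hat\nu(I\times\RR)$. The same argument applies when $b<a$. A finite measure on $\RR$ has a finite derivative almost everywhere. Hence for almost all $a\in E$,
\begin{equation}\label{second}
f(b)-f(a)-f'(a)(b-a)=O((b-a)^2)\quad\mbox{for }b\in E.
\end{equation}

\begin{Lemma}\label{Legendre}
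Suppose that $f$ agrees on a compact set $E_1\subset E$ with a $C^2$ function $F$, and that $F''\ne0$. For almost all $x\in E_1$, $f_\xi(x)$ is a critical value of $\hat A_\xi$ at $\xi=F'(x)$. The map of Lemma \ref{Minimum} is surjective there if $F''>0$, and injective if $F''<0$.
\end{Lemma}

\begin{proof}
We treat $F''>0$, the other case being the same. Let $\nu'$ be the restriction of $\hat\nu$ to the complement of the graph of $f|_{E_1}$. For almost all $x_0\in E_1$, the disc of radius $r$ about $(x_0,f(x_0))$ has $\nu'$-measure $o(r)$ (2.10.19 \cite{F}), and $E_1$ has density one at $x_0$. Choose $a,b\in E_1$ within $o(r)$ of $x_0-r$ and $x_0+r$.

For $x\in E_1\cap(a,b)$ and $\xi=F'(x)$, the function $f_\xi$ has a strict minimum on $E_1\cap[a,b]$ at $x$. If the conclusion fails at $x$, then Lemma \ref{Minimum} gives a critical value less than $f_\xi(x)$ which is located in $[a,b]$. Its point in $\RR^2$ is off the graph of $f|_{E_1}$, and within $O(r)$ of $(x_0,f(x_0))$. So these $\xi$, and hence these $x$, have outer measure $o(r)$. By the Lebesgue density theorem the exceptional set is null.
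\end{proof}

\subsection{Proof of Theorem \ref{Structure}}
Fix a sheet and a value of $s$. By Fubini's theorem, (\ref{second}) holds on almost every line in each of the directions $e_i$ and $e_i+e_j$. After dividing the sheet into countably many pieces and discarding a null set, we may assume that its constant is uniform.

For almost all $x$ in a piece, the $t$ for which $x+te_i$ and $x+te_i+te_j$ lie in the piece have density one at $0$. Computing $f(x+te_i+te_j)-f(x)$ in one step and in two steps gives
$$
\partial_jf(x+te_i)-\partial_jf(x)=O(t)
$$
for these $t$. By 3.1.4 and 3.1.8 \cite{F}, we may divide further so that $\partial_xf$ is Lipschitz on each piece.

For almost all $x$, the points $x'$ such that all vertices of the coordinate path from $x$ to $x'$ lie in the piece have density one at $x$. Adding (\ref{second}) along this path gives
$$
f(x')-f(x)-\partial_xf(x)\cdot(x'-x)=O(|x'-x|^2)
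$$
for these $x'$. By the theorem of Liu and Tai \cite{LT}, together with 3.1.15 \cite{F}, a function having such an approximate first order Taylor polynomial almost everywhere agrees with a $C^2$ function outside a set of arbitrarily small measure. This proves the first assertion of the theorem.

It also shows that $\nu_P=|\alpha_P(\tau)|\,\sigma_P$, where $\sigma_P$ is the integral over $s$ of $g$-dimensional measure, with multiplicities, on subsets of countably many $C^1$ Lagrangian submanifolds. Their tangent planes $\tau$ are transverse to $P$. We must show that $\sigma_P=\sigma_{P'}$ where $\tau$ is transverse to both $P$ and $P'$.

First suppose that $P$ and $P'$ lie on a pencil. After a symmetry and a shift, $P=P_0$, and $P'$ corresponds to the Legendre transform in one variable $x$. Let $y$ denote the other variables together with $s$. The plane $\tau$ is transverse to $P'$ when $\partial_x^2f\ne0$. The difference $\mu(\tau,P')-\mu(\tau,P)$ is $0$ if $\partial_x^2f>0$, and is $1$ if $\partial_x^2f<0$.

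By Lemma \ref{Legendre}, at almost every such point the transform has the critical value $\hat f=f-\xi x$ at $\xi=\partial_xf$, with at least the same multiplicity for each graded plane $\tau$. Differentiating along the line gives $\partial_\xi\hat f=-x$. On each of countably many pieces, the map $(x,y)\mapsto(\xi,y)$ is injective and preserves null sets in both directions.

To compare the derivatives in $y$, fix $x$ and $\xi$. At almost every point, the $y'$ for which $(x,y')$ and $(\xi,y')$ lie in the two sheets have density one at $y$. By (ii) and the functoriality of the interleavings, the map of Lemma \ref{Minimum} remains nonzero for such $y'$ near $y$. By (i), $\hat f(\xi,y')-f(x,y')+\xi x$ does not change sign. It vanishes at $y$, so $\partial_y\hat f=\partial_yf$.

Thus the 1-jets and the velocities correspond. Two $C^1$ submanifolds of the same dimension have the same tangent planes almost everywhere on their intersection. Hence $\sigma_{P'}\ge\sigma_P$ where $\tau$ is transverse to both planes, and equality follows by exchanging $P$ and $P'$.

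In general, the Lagrangians transverse to a given $\tau$ form an affine space of symmetric matrices. So $P$ and $P'$ can be joined, up to shift, by a chain of planes transverse to $\tau$ in which consecutive members lie on a pencil. The same chain works for all nearby $\tau$, so countably many chains suffice. The measures $\sigma_P$ therefore glue to a measure $\sigma$. It is finite, because the sum of the $|\alpha_P(\tau)|$ over the $2^g$ coordinate Lagrangians has a positive lower bound. \qed

\end{document}
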